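\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\Cs}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\orb}[1]{\|#1\|_{\mathrm{orb}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Duh}{Duh}

\title[The stochastic Yang-Mills equation in the DeTurck gauge]{Global well-posedness of the two-dimensional stochastic Yang-Mills equation in the DeTurck gauge}
\author{Claude}
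\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stochastic Yang-Mills heat equation on the two-dimensional torus almost surely has a global solution, for every compact structure group and every initial datum. Global existence was previously known only modulo gauge transformations. We also prove that the equation has an invariant probability measure if and only if the Lie algebra is semisimple. This measure is unique and attracts all solutions in total variation. The main point is that the noise destroys the bubbles of the harmonic map heat flow which governs the motion along gauge orbits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a compact Lie group whose Lie algebra $\g$ carries an $\Ad$-invariant inner product. A connection on the trivial $G$-bundle over $\T^2=(\R/2\pi\mathbb Z)^2$ is a map $A\colon\T^2\to\g^2$. Its Yang-Mills action is unchanged by the gauge transformations
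\[
A^g=gAg^{-1}-(\nabla g)g^{-1},\qquad g\colon\T^2\to G.
\]
Parisi and Wu \cite{PW} proposed to study the Yang-Mills measure through its Langevin dynamics. Gauge invariance makes these dynamics degenerate. The standard remedy, due to Zwanziger \cite{Zw} and DeTurck \cite{DeT}, is to add a drift tangent to the gauge orbits. This leads to the stochastic Yang-Mills heat equation
\begin{equation}\tag{SYM}\label{SYM}
\partial_tA_i=\Delta A_i+[A_j,2\partial_jA_i-\partial_iA_j]+[[A_i,A_j],A_j]+\xi_i,\qquad A(0)=A_0,
\end{equation}
where $\xi$ is a $\g^2$-valued space-time white noise.

Chandra, Chevyrev, Hairer, and Shen \cite{CCHS} proved local well-posedness and gauge-covariance of \eqref{SYM} with regularity structures. Bringmann and Cao \cite{BC} gave a para-controlled proof. Chevyrev and Shen \cite{CS} then established the invariance of the Yang-Mills measure and global existence modulo gauge transformations. Very recently, Bringmann, Cao, Hairer, and Zhao \cite{BCHZ} obtained uniform-in-time bounds and a unique invariant measure by stochastic quantization, also in the presence of a Higgs field.

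The global object in \cite{CS,BCHZ} is a Markov process on gauge orbits. It is constructed by restarting \eqref{SYM} from a smaller representative of the orbit whenever the solution becomes large. These results therefore leave open whether \eqref{SYM} itself blows up. The survey \cite{Che} points out that even the blow-up times of gauge-equivalent data could not be compared.

There is a concrete reason to fear blow-up, which is discussed in the introduction of \cite{BC}. Without noise, a pure gauge $A=0^g$ evolves by the harmonic map heat flow of $g$. On planar domains, this flow forms finite-time singularities for the target $S^2\subset\mathrm{SU}(2)$ \cite{CDY,DPW}. Gauge-invariant estimates cannot detect them. In this article, we show that the noise prevents such singularities.

\subsection{Main results}

We fix a small $0<\kappa\le10^{-4}$. Let $\X$ and $\mathcal G$ be the closures of the smooth maps in $\Cs^{-\kappa}(\T^2\to\g^2)$ and $\Cs^{1-\kappa}(\T^2\to G)$. As in \cite{BC}, $A_{\le N}$ denotes the solution of \eqref{SYM} with $\xi$ replaced by its spatial Littlewood-Paley truncation $P_{\le N}\xi$, where $N$ is dyadic. The main theorem of \cite{BC} states that $A_{\le N}$ converges on a short random time interval.

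\begin{theorem}[Global well-posedness]\label{thm:gwp}
Let $G$ be any compact Lie group and let $A_0\in\X$. Almost surely, the following holds for every $T<\infty$. The solutions $A_{\le N}$ exist on $[0,T]$ for all sufficiently large $N$, and they converge in $C([0,T],\X)$ as $N\to\infty$.
\end{theorem}

No gauge transformation is applied in Theorem \ref{thm:gwp}. As a consequence, gauge-covariance also holds for all times.

\begin{corollary}[Global gauge-covariance]\label{cor:cov}
Let $B$ solve \eqref{SYM} with datum $b\in\X$, and let $g_0\in\mathcal G$. Almost surely, the solution of
\begin{equation}\label{eq:g}
\partial_tg=\Delta g-\partial_jg\,g^{-1}\partial_jg+g[B_j,g^{-1}\partial_jg],\qquad g(0)=g_0,
\end{equation}
is global. Furthermore, $\Ad_g\xi$ is a white noise, and $B^g$ is the solution of \eqref{SYM} with datum $b^{g_0}$ and noise $\Ad_g\xi$.
\end{corollary}

Our second theorem determines the long-time behavior. Let $\mathsf P_t$ be the Markov semigroup of \eqref{SYM} on $\X$.

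\begin{theorem}[Invariant measure]\label{thm:inv}
The semigroup $\mathsf P_t$ has an invariant probability measure $\nu$ if and only if $\g$ is semisimple. In that case, $\nu$ is unique, and $\mathsf P_t(a,\cdot)\to\nu$ in total variation as $t\to\infty$ for every $a\in\X$. If $G$ is also connected, the image of $\nu$ on gauge orbits is the Yang-Mills measure of the trivial bundle.
\end{theorem}

Thus the stationary state of Zwanziger's stochastic gauge fixing \cite{Zw} exists as a measure on connections.

We now describe the proof informally. By \cite{CS}, the orbit stays under control. We can therefore write $A=B^g$ with $B$ bounded, and the task is to control the solution of \eqref{eq:g}. Suppose that $\|\nabla g\|_{L^\infty}\sim\Lambda\gg1$. At the length scale $\Lambda^{-1}$, equation \eqref{eq:g} is a small perturbation of the harmonic map heat flow. So either $g$ dissipates Dirichlet energy, or it stays close to a nonconstant harmonic map $\R^2\to G$. We use three observations.
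\begin{enumerate}[label=(\roman*)]
\item If $\g$ is semisimple, every such harmonic map is unstable.
\item The gauge transformation between two solutions of \eqref{SYM} solves a \emph{linear} equation, which is almost self-adjoint near harmonic maps. Hence two solutions that differ by $\Lambda^{-C}$ in an unstable direction separate within $O(\log\Lambda)$ units of rescaled time.
\item The laws of these two solutions quickly become close in total variation.
\end{enumerate}
It follows that, with high probability, $g$ moves a unit distance in rescaled time $O(\log\Lambda)$. This costs energy at least $c/\log\Lambda$. Since $\sum_k1/\log2^k=\infty$, finite energy cannot pay for infinitely many doublings of $\Lambda$. When the energy is large and spread out, the same mechanism acts at many points at once. It then beats the energy supplied by $B$, and $g$ comes down from infinity.

\begin{remark}[Related ideas]
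Logarithmic exit times from unstable equilibria go back to Kifer \cite{Kif}. In \cite{BCHZ}, the noise is used to push the dynamics away from Yang-Mills connections. That argument concerns the motion of the orbit, whereas ours concerns the motion inside it. Hocquet \cite{Hoc} proved that a symmetry-preserving noise causes blow-up of the harmonic map heat flow into $S^2$. This does not conflict with our results, since holomorphic bubbles in $S^2$ are stable.
\end{remark}

\subsection{Open problems}

The null set in Theorem \ref{thm:gwp} depends on $A_0$, while the local existence time in \cite{BC} is uniform on bounded sets. We expect that some exceptional, noise-dependent data do blow up when $\g$ is non-Abelian, but we do not prove this. We also obtain no rate of convergence in Theorem \ref{thm:inv}, and we do not treat a Higgs field.

\subsection{Overview of the article}

Section \ref{sec:prelim} collects the local theory, parabolic estimates, and the input from \cite{CS}. Observations (i) and (ii) are proved in Section \ref{sec:instab}, and are combined with (iii) in Section \ref{sec:noise}. Section \ref{sec:down} contains the energy argument, and Section \ref{sec:proofs} the proofs of the main results. To apply \cite{CS}, we must know that the solutions of \cite{BC} and \cite{CCHS} agree. This question was raised in \cite{BC}. We answer it in Appendix \ref{app}, along the route suggested there.

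\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

The algebra $\g$ is the orthogonal sum of its center and a semisimple ideal. The central component of $A$ decouples and solves the linear stochastic heat equation. It is global, and its spatial mean is a Brownian motion. This proves the ``only if'' part of Theorem \ref{thm:inv}, and reduces both theorems to the case where \emph{$G$ is connected and semisimple}. We assume this from now on. Proposition \ref{prop:local} and Lemma \ref{lem:cov} do not use the assumption.

We view $G$ as a group of unitary matrices. In deterministic estimates we use the inner product $\operatorname{Re}\operatorname{tr}(XY^*)$. The norm of $\X$ is written $\|\cdot\|$, and $D_r$ is the disc of radius $r$ around the origin. Norms on discs are infima over extensions. As in the computations of \cite{BC}, the symbol of $P_{\le N}$ has the symmetries of the square. Implicit constants may depend on $G$ and $\kappa$.

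To \emph{rescale at $(t_0,x_0,\Lambda)$} means to set $(t,x)=(t_0+\Lambda^{-2}s,x_0+\Lambda^{-1}y)$ with $y\in\R^2$, and to multiply connections by $\Lambda^{-1}$. We keep the same letters for rescaled objects. Equation \eqref{eq:g} is invariant under rescaling. A connection of norm $K$ has rescaled $\Cs^{-\kappa}$-norm $\lesssim K\Lambda^{\kappa-1}$.

\subsection{Local theory}

Let $H_t=e^{t(\Delta-1)}$ and $\Duh F(t)=\int_0^tH_{t-s}F(s)\,ds$. Let $\Phi^N(a,F)$ be the solution of \eqref{SYM} with datum $a$ and with $\xi$ replaced by $P_{\le N}\xi+F$. On an interval $[0,\tau]$ with $\tau\le 1$, set
\[
\|w\|_\circ=\sup_t\big(\|w(t)\|+t^{2\kappa}\|w(t)\|_{L^\infty}+t^{1/2}\|w(t)\|_{\Cs^{1-2\kappa}}\big),\qquad \|F\|_*=\|\Duh F\|_{\mathcal S^{2-5\kappa}}.
\]
Here $\mathcal S^{2-5\kappa}$ is the weighted solution space of \cite[Section 2]{BC}. We need only the bounds
\begin{equation}\label{eq:star}
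\|F\|_*\lesssim\sup_t\|F(t)\|,\qquad \|\tau^{-1}H_ta\|_*\lesssim\|a\|.
\end{equation}
They follow from the Schauder and heat estimates there, since $\Duh(\tau^{-1}H_ta)=(t/\tau)H_ta$.

\begin{proposition}[Local theory \cite{BC}]\label{prop:local}
There are a constant $C_0\ge1$ and events $\Omega_S$, $S\ge2$, with $\PP(\Omega_S^c)\le C_0e^{-S^2/C_0}$, on which the following holds. Let $\tau\le S^{-C_0}$, and let $\|a\|,\|a'\|,\|F\|_*,\|F'\|_*\le S$.
\begin{enumerate}[label=(\roman*)]
\item $\Phi^N(a,F)$ exists on $[0,\tau]$, and $\Phi^N(a,0)$ converges in $C([0,\tau],\X)$, uniformly in $a$.
\item $\|\Phi^N(a,F)-\Phi^N(a',F')\|_\circ\le C_0(\|a-a'\|+\|F-F'\|_*)$.
\item $\Phi^N_t(a,F)=H_t(a-Z_N(0))+Z_N(t)+\Duh F(t)+\mathcal R(t)$, where $\|\mathcal R\|_\circ\le S^{C_0}\tau^{1/4}$.
\end{enumerate}
Here $Z_N$ is the sum of the linear and quadratic stochastic objects. It converges in $C([0,1],\X)$ and has norm at most $S^{C_0}$.
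\end{proposition}

\begin{proof}
For $F=0$, this is proved in \cite[Sections 5 and 6]{BC}. The fixed point map there is a $\frac12$-contraction, and its nonlinear part gains a factor $\tau^{1/4}$. The datum enters only through the additive term $H_ta$ in the equation for the smooth remainder, which lies in $\mathcal S^{2-5\kappa}$. A forcing $F$ only adds $\Duh F$ to that term, so the same contraction argument applies.
\end{proof}

By the Borel-Cantelli lemma, almost surely, for all large $k$ the time shifts of $\Omega_k$ occur at all times in $2^{-k}\mathbb N\cap[0,k]$. Iterating Proposition \ref{prop:local} on these grids gives a maximal solution $A$ with lifetime $T^*$. It is the locally uniform limit of $A_{\le N}$ on $[0,T^*)$, it depends continuously on the datum, and it is unbounded if $T^*<\infty$. It is a strong Markov process, whose law we denote by $\PP_a$. Theorem \ref{thm:gwp} asserts that $T^*=\infty$. Taking $S=t^{-1/C_0}$ gives
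\begin{equation}\label{eq:life}
\PP_b(T^*\le t)\le t^{100}\qquad\text{if }\|b\|\le K\text{ and }t\le t(K).
\end{equation}

\subsection{Linear estimates}

Consider the system
\begin{equation}\label{eq:lin}
\partial_sw=\Delta w+p_j\partial_jw+qw+f,
\end{equation}
whose matrix coefficients $p_j,q$ are bounded in $L^\infty_s\Cs^{-\kappa}$. Constants below depend on this bound. Let $\Y^\beta$ be either $H^\beta(\R^2)$ or $\Cs^\beta(\R^2)$.

\begin{lemma}\label{lem:lin}
\begin{enumerate}[label=(\alph*)]
\item For $0\le\beta_0\le\beta\le7/4$,
\[
\|w(s)\|_{\Y^\beta}\lesssim e^{Cs}\big(s^{-(\beta-\beta_0)/2}\|w(0)\|_{\Y^{\beta_0}}+\|f\|_{L^\infty_s\Y^{-2\kappa}}\big).
\]
The same holds with $w$ and $f$ multiplied by $e^{\pm\langle y\rangle}$. If $q=f=0$, then also $\|\nabla w(s)\|_{L^\infty}\lesssim e^{Cs}\|\nabla w(0)\|_{L^\infty}$.
\item If $w\in L^\infty_s\Cs^{7/4}$ solves \eqref{eq:lin} on $[-1,0]\times D_2$, with coefficients bounded there, then
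\[
\|w(0)\|_{\Cs^{7/4}(D_1)}\lesssim\sup_s\big(\|w(s)\|_{L^2(D_2)}+\|f(s)\|_{\Cs^{-\kappa}(D_2)}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by an element of $\Cs^{-\kappa}$ maps $\Y^{1/4}$ into $\Y^{-2\kappa}$. Duhamel's formula and the singular Gronwall inequality give (a) for $\beta=\max(\beta_0,5/4)$. Inserting this bound into Duhamel's formula gives the other values of $\beta$. For the gradient bound, estimate $\nabla w$ in the same way, first in $\Cs^{1/4}$ and then in $L^\infty$. Conjugation with $e^{\pm\langle y\rangle}$ preserves the form of \eqref{eq:lin}.

For (b), apply (a) to $w$ times a cutoff. This bounds the $L_s^\infty\Cs^{7/4}$-norm on a cylinder by $f$ and the $L_s^\infty\Cs^{5/4}$-norm on a larger one. The constant is polynomial in the inverse distance between the cylinders. Interpolate between $\Cs^{7/4}$ and $L^2$, and absorb by the usual iteration over nested cylinders.
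\end{proof}

\subsection{Gauge transformations}

Let $B$ be the solution with datum $b$. Equation \eqref{eq:g} has a maximal solution on $[0,T_g)$, where $T_g\le T^*(B)$. It is continuous in $\Cs^{7/4}$ for positive times. With $A=B^g$, the equation is equivalent to
\begin{equation}\label{eq:link}
\partial_jg=gB_j-A_jg,\qquad \partial_tg=g\dv B-(\dv A)g.
\end{equation}
Taking the divergence of the first identity gives
\begin{equation}\label{eq:glin}
\partial_tg=\Delta g+A_j\partial_jg-(\partial_jg)B_j.
\end{equation}
The relation \eqref{eq:link} is transitive. If $g$ and $g'$ relate $B$ to $A$ and $A'$, then $u=g'g^{-1}$ relates $A$ to $A'$. Hence
\begin{equation}\label{eq:u}
\partial_tu=\Delta u+A'_j\partial_ju-(\partial_ju)A_j.
\end{equation}

\begin{lemma}\label{lem:cov}
Let $\xi^g$ equal $\Ad_g\xi$ before $T_g$ and $\xi$ afterwards. Then $\xi^g$ is a white noise in the filtration of $\xi$. If $A$ is the solution with datum $b^{g_0}$ and noise $\xi^g$, then $A=B^g$ on $[0,T_g\wedge1)$, and $T_g\wedge1=T^*(A)\wedge T^*(B)\wedge1$.
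\end{lemma}

\begin{proof}
In \cite{BC}, $\Ad_g\xi$ is the limit of the Young products $\Ad_gP_{\le N}\xi$. The process $g$ is adapted, and for positive times it is H\"older continuous in time with exponent above $1/2$. These products are therefore It\^o integrals, and so is their limit. Since $\Ad_g$ is orthogonal, L\'evy's characterization shows that $\xi^g$ is a white noise. The identity $A=B^g$ on $[0,T_g\wedge1)$ is the gauge-covariance theorem proved in \cite[Section 7]{BC}. As long as $A$ and $B$ are bounded, \eqref{eq:glin} and Lemma \ref{lem:lin} bound $g$ in $\Cs^{7/4}$, so that $g$ can be continued.
\end{proof}

Part (c) of the next lemma is the $\eps$-regularity of Struwe \cite{Str}, adapted to rough $B$.

\begin{lemma}\label{lem:reg}
There are $\eps_0,c_1>0$ with $c_1\le1/20$ and $200c_1^2\le\eps_0$ such that the following holds. Let $g$ solve \eqref{eq:g} in rescaled variables, with $\|B(s)\|_{\Cs^{-\kappa}}\le1$.
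\begin{enumerate}[label=(\alph*)]
\item If $|\nabla g|\le4$ on $[-1,0]\times D_2$, then $\|g(0)\|_{\Cs^{7/4}(D_1)}\lesssim1$.
\item If $\|\nabla g(0)\|_{L^\infty}\le c_1$, then $g$ exists on $[0,3]$ and $|\nabla g|\le1/2$ there.
\item If $\int_{D_1}|\nabla g(s)|^2\le\eps_0$ for all $s\in[-1,0]$, then $|\nabla g(0,0)|\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Wherever $|\nabla g|\le4$, the connection $A=B^g$ is bounded in $\Cs^{-\kappa}$. Thus Lemma \ref{lem:lin}, applied to \eqref{eq:glin}, gives (a). Together with a continuity argument, it also gives (b).

For (c), choose $r\in[0,1)$ maximizing $(1-r)\lambda$, where $\lambda$ is the maximum of $|\nabla g|$ on $[-r^2,0]\times \overline{D_r}$. Let $\lambda$ be attained at $(s_1,y_1)$. If $(1-r)\lambda\le4$, we are done. Otherwise $|\nabla g|\le2\lambda$ on $[s_1-\lambda^{-2},s_1]\times(y_1+D_{2/\lambda})$. Rescaling by $\lambda$ and using (a), we obtain $\int_{y_1+D_{1/\lambda}}|\nabla g(s_1)|^2\gtrsim1$. This is impossible for small $\eps_0$.
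\end{proof}

\subsection{The orbit process}

Set $\orb a=\inf\{\|b\|:a=b^{g_0},\ g_0\in\mathcal G\}$. The following consequence of \cite{CS} is derived in Appendix \ref{app}.

\begin{proposition}\label{prop:orbit}
There is a random datum, independent of $\xi$, whose solution has the following property. For all $\eps,T>0$ there is $K$ such that, for every $t_1\ge0$,
\[
\PP\big(\orb{A(t)}\ge K\text{ for some }t\in[t_1,t_1+T]\cap[0,T^*)\big)\le\eps.
\]
If $T^*=\infty$ almost surely, then the orbit of $A(t)$ is distributed according to the Yang-Mills measure for every $t$.
\end{proposition}

\section{Instability along gauge orbits}\label{sec:instab}

This section is deterministic. For a connection $A$ and a test function $\phi\colon\R^2\to\g$, the Faddeev-Popov form is
\[
Q_A(\phi)=\int|\nabla\phi|^2-\langle[A_j,\partial_j\phi],\phi\rangle.
\]
We call $\phi\in C_c^\infty(D_M,\g)$ an \emph{$M$-unstable direction} for $A$ if
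\[
\|\phi\|_{L^2}=1,\qquad\|\phi\|_{C^2}\le M,\qquad Q_A(\phi)\le-1/M.
\]

\subsection{A Liouville theorem}

A map $g$ is harmonic exactly when the flat connection $-(\nabla g)g^{-1}$ is divergence-free.

\begin{proposition}\label{prop:liouville}
Let $a$ be a smooth, flat, divergence-free connection on $\R^2$. If $Q_a\ge0$ on $C_c^\infty(\R^2,\g)$, then $a=0$.
\end{proposition}

For finite energy, this is the known instability of harmonic spheres in $G$ \cite{BRS}. The first step below is related to the boundedness of the Gribov region \cite{DZ} and to the BMO criterion for form-bounded drifts \cite{MV}.

\begin{proof}
Write $a=(-\partial_2\psi,\partial_1\psi)$. Flatness reads $\Delta\psi=-[a_1,a_2]$, and hence
\begin{equation}\label{eq:H}
[a_j,\partial_j\psi]=2[a_1,a_2]=-2\Delta\psi.
\end{equation}

\emph{Step 1: Mean oscillation.} Let $X,Y\in\g$ be orthonormal and let $v,w$ be scalar test functions. Since $\dv a=0$,
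\[
Q_a(vX+wY)=\|\nabla v\|_{L^2}^2+\|\nabla w\|_{L^2}^2-2\int\langle a_j,[X,Y]\rangle\,w\,\partial_jv.
\]
So the last integral is at most $\|\nabla v\|_{L^2}\|\nabla w\|_{L^2}$ in absolute value. Choose $v=y_j$ on $D_r$, with $\|\nabla v\|_{L^2}\lesssim r$. Brackets span $\g$, and therefore $|\int w\nabla\psi|\lesssim r\|\nabla w\|_{L^2}$ for all $w\in C_c^\infty(D_r)$. The Ne\v cas inequality on a disc, which is scale-invariant, now gives
\begin{equation}\label{eq:bmo}
\inf_{c\in\g}\|\psi-c\|_{L^2(D_r)}\lesssim r.
\end{equation}

\emph{Step 2: An explicit test function.} For a scalar cutoff $\chi$, identity \eqref{eq:H} and an integration by parts give
\begin{align*}
Q_a(\chi\psi)&=\int|\nabla(\chi\psi)|^2+2\chi^2\langle\Delta\psi,\psi\rangle\\
&=-\int|\nabla(\chi\psi)|^2+2\int|\nabla\chi|^2|\psi|^2.
\end{align*}
This also holds with $\psi-c$ in place of $\psi$. Hence
\[
\int_{D_r}|\nabla\psi|^2\lesssim r^{-2}\inf_c\int_{D_{2r}\setminus D_r}|\psi-c|^2.
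\]
By \eqref{eq:bmo}, we obtain $\nabla\psi\in L^2(\R^2)$. By the Poincar\'e inequality on the annulus, the right-hand side then tends to zero as $r\to\infty$.
\end{proof}

\begin{corollary}\label{cor:unstable}
For every $C\ge1$ there is $M$ such that the following holds. Suppose that $g\colon D_M\to G$ satisfies $\|g\|_{\Cs^{7/4}(D_M)}\le C$ and $|\nabla g(0)|\ge1/C$, and that
\[
\|A+(\nabla g)g^{-1}\|_{\Cs^{-\kappa}(D_M)}+\|\dv A\|_{\Cs^{-1-\kappa}(D_M)}\le1/M.
\]
Then $A$ has an $M$-unstable direction.
\end{corollary}

\begin{proof}
Otherwise take counterexamples $(g_M,A_M)$ with $M\to\infty$. Along a subsequence, $g_M\to g$ in $C^1_{\mathrm{loc}}$, and $A_M\to a=-(\nabla g)g^{-1}$ as distributions. The limit $a$ is nonzero, flat, and divergence-free. It is smooth by elliptic regularity for $\Delta g=\partial_jg\,g^{-1}\partial_jg$. Proposition \ref{prop:liouville} provides $\phi$ with $\|\phi\|_{L^2}=1$ and $Q_a(\phi)<0$. Since $Q_{A_M}(\phi)\to Q_a(\phi)$, this $\phi$ is $M$-unstable for $A_M$ when $M$ is large.
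\end{proof}

\subsection{Separation of gauge-equivalent solutions}

Let $L$ be a large integer and $R=L^2$.

\begin{definition}
A continuous path of connections on $[0,L]$ is \emph{$(M,\delta)$-stagnant} if $\sup_s\|A(s)\|_{\Cs^{-\kappa}(D_{R/2})}\le M$ and $\sum_{n=0}^{L-1}\eta_n(A)\le\delta$, where
\[
\eta_n(A)=\sup_{s\in[n,n+1]}\Big(\|A(s)-A(n)\|_{\Cs^{-\kappa}(D_{R/2})}+\|\dv A(s)\|_{\Cs^{-1-\kappa}(D_{R/2})}\Big).
\]
\end{definition}

\begin{proposition}[Separation]\label{prop:sep}
For every $M\ge1$ there is $\delta_1>0$ such that the following holds for all large $L$. Let $A,A'$ be $(M,\delta_1)$-stagnant, and let $\phi$ be an $M$-unstable direction for $A(0)$. Let $u\in L_s^\infty\Cs^{7/4}$ be a $G$-valued solution of \eqref{eq:u} on $[0,L]\times D_{R/2}$, with
\[
u(0)=e^{\alpha\phi},\qquad A'(0)=A(0)^{u(0)},\qquad 0<\alpha\le\delta_1.
\]
Then $\alpha\le e^{-L/(6M)}$.
\end{proposition}

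We use a discrete form of the logarithmic convexity method \cite{AN}, which requires no spectral gap.

\begin{proof}
Constants may depend on $M$. Let $\zeta$ and $\tilde\zeta$ be cutoffs to $D_{R/4}$ and $D_{R/3}$, with transition layers of width one. The operators $p_jX=\tilde\zeta(A'_jX-XA_j)$ on matrices are skew-adjoint. Let $z$ solve
\[
\partial_sz=\Delta z+p_j\partial_jz,\qquad z(0)=\alpha^{-1}(e^{\alpha\phi}-1),
\]
on $\R^2$. Then $z(0)=\phi+O(\alpha)$ in $H^2$. By Lemma \ref{lem:lin},
\begin{equation}\label{eq:tail}
\|e^{\langle y\rangle}z(s)\|_{H^{7/4}}\lesssim e^{Cs}.
\end{equation}
Let $\tau$ be the reciprocal of a large integer, and set $N_k=\|z(k\tau)\|_{L^2}$ and $r_k=N_k/N_{k-1}$. We choose $\tau$ first and then $\delta_1$.

\emph{Step 1: Initial growth.} On $[0,1]$, the function $z$ is bounded in $H^{7/4}$ and Lipschitz in time with values in $H^{-1/4}$. Hence $\|z(s)-\phi\|_{H^{5/4}}\lesssim\alpha+s^{1/4}$. On the support of $\phi$, we have $p_j=[A_j(0),\cdot\,]+O(\delta_1)$ in $\Cs^{-\kappa}$. For $s\le\tau$, it follows that
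\[
\frac{d}{ds}\langle z,\phi\rangle_{L^2}=-Q_{A(0)}(\phi)+O(\delta_1+\tau^{1/4})\ge\frac1{2M}.
\]
Thus $N_0=1+O(\delta_1)$ and $r_1\ge1+\tau/(3M)$.

\emph{Step 2: Persistence of growth.} For $s\in[0,\tau]$, let $z_\pm$ and $p_\pm$ be the values at time $k\tau\pm s$. By skew-adjointness,
\[
\frac d{ds}\langle z_+,z_-\rangle_{L^2}=\big\langle(p_+-p_-)\cdot\nabla z_+-(\dv p_-)z_+,z_-\big\rangle_{L^2}.
\]
Let $\bar\eta_k$ be the sum of $\eta_n(A)+\eta_n(A')$ over those $n$ for which $[n,n+1]$ meets $[(k-1)\tau,(k+1)\tau]$. Split the integrand using $1=\zeta+(1-\zeta)$. The product maps $H^{5/4}\times H^{5/4}$ into $B^{9/8}_{1,1}$, and $H^{1/4}\times H^{5/4}$ into $B^{1/8}_{1,1}$. By Lemma \ref{lem:lin}, the first part is therefore at most
\[
C\bar\eta_k\|z_+\|_{H^{5/4}}\|z_-\|_{H^{5/4}}\lesssim\bar\eta_k\,s^{-5/8}(\tau-s)^{-5/8}N_kN_{k-1}.
\]
By \eqref{eq:tail}, the second part is $O(e^{CL-R/4})$. Integrating in $s$ and using Cauchy-Schwarz, we obtain
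\[
N_k^2\le N_{k+1}N_{k-1}+C_\tau\bar\eta_kN_kN_{k-1}+e^{-R/5}.
\]
As long as $N_{k-1},N_k\ge1/2$, this says that $r_{k+1}\ge r_k-C_\tau\bar\eta_k-4e^{-R/5}$. Since $\sum_k\bar\eta_k\lesssim\delta_1/\tau$, induction gives $r_k\ge1+\tau/(4M)$ for all $k\le L/\tau$. Therefore
\begin{equation}\label{eq:lower}
\|z(L)\|_{L^2}\ge\tfrac12e^{L/(5M)}.
\end{equation}

\emph{Step 3: Upper bound.} The function $w=\alpha^{-1}\zeta(u-1)$ has the same datum as $z$. It solves the same equation, up to a forcing $f$ supported in $R/4\le|y|\le R/4+1$. Near this annulus, $u-1$ vanishes initially, so it extends by zero to a solution for negative times. Since $u$ is unitary, Lemma \ref{lem:lin}(b) gives $\|f\|_{\Cs^{-\kappa}}\lesssim1/\alpha$. Lemma \ref{lem:lin}(a) then yields
\[
\|e^{-\langle y\rangle}(w-z)(L)\|_{L^2}\lesssim\alpha^{-1}Re^{CL-R/4}.
\]
We use this and $|w|\lesssim1/\alpha$ on $D_{R/8}$, and \eqref{eq:tail} outside $D_{R/8}$. This gives $\|z(L)\|_{L^2}\lesssim R/\alpha$. Comparison with \eqref{eq:lower} completes the proof.
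\end{proof}

\section{The effect of the noise}\label{sec:noise}

In this section and the next, we fix $K\ge1$, a datum with $\|b\|<K$, and $g_0\in\mathcal G$. Let $B$, $g$, and $A$ be as in Lemma \ref{lem:cov}, and set
\[
\sigma=\tfrac12\wedge\inf\{t:\|B(t)\|\ge K\}.
\]
All estimates are uniform in $b$ and $g_0$. Given constants $C_1,\delta>0$, we associate to a scale $\Lambda$ the parameters $L=\lceil C_1\log\Lambda\rceil$ and $R=L^2$.

\begin{definition}\label{def:linger}
We say that $g$ \emph{lingers at} $(t_0,x_0,\Lambda)$ if
\[
[t_0-3\Lambda^{-2},t_0+L\Lambda^{-2}]\subset(0,T_g)\cap[0,\sigma],\qquad\|\nabla g(t_0)\|_{L^\infty}\le\Lambda^{3/2},
\]
and the rescaled map satisfies
\begin{enumerate}[label=(\roman*)]
\item $|\nabla g|\le4$ on $[-3,L]\times D_R$,
\item $|\nabla g(0,0)|\ge c_1/2$,
\item $\sum_{n=-3}^{L-1}d_n\le\delta$, where $d_n=\sup_{s\in[n,n+1]}\|g(s)-g(n)\|_{L^2(D_R)}$.
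\end{enumerate}
\end{definition}

\begin{proposition}[No lingering]\label{prop:linger}
There are $C_1,\delta>0$ such that the following holds. Let $t_0$ be a stopping time, and let $x_0$ and $\Lambda$ be $\mathcal F_{t_0}$-measurable, with $\Lambda$ sufficiently large depending on $K$. Then
\[
\PP\big(g\text{ lingers at }(t_0,x_0,\Lambda)\,\big|\,\mathcal F_{t_0}\big)\le\Lambda^{-10}.
\]
\end{proposition}

We first prove a quantitative strong Feller property. The argument is of Bismut-Elworthy-Li type. For general singular SPDEs, the qualitative property is due to Hairer and Mattingly \cite{HM}.

\begin{lemma}[Coupling]\label{lem:couple}
There is $\ell_0$ such that the following holds for all large $S$. If $\|a\|,\|a'\|\le S$ and $\|a-a'\|\le S^{-\ell_0}$, then $\PP_a$ and $\PP_{a'}$ have a coupling $(A,A')$ with the following property. With probability at least $1-S^{-10}$, the lifetimes agree, $\sup_t\|A(t)-A'(t)\|\le1$, and $A(t)=A'(t)$ for $t\ge1/S$.
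\end{lemma}

\begin{proof}
Let $\tau=S^{-C_0}$ and $\ell_0=2C_0+12$. Let $a(t)$ equal $a'$ on $[0,\tau/2]$, and then move linearly to $a(\tau)=a$. At fixed $N$ the equation is classical, so its solution is differentiable in the datum. The process $\tilde A_N(t)=\Phi^N_t(a(t),0)$ equals $\Phi^N_t(a',F_N)$, where
\[
F_N(t)=D_a\Phi^N_t(a(t),0)\,\dot a(t).
\]
On $\Omega_S$, Proposition \ref{prop:local}(ii) gives $\|F_N\|_{L^\infty_{t,x}}\le\tau^{-2}\|a-a'\|\le S^{-12}$. We redefine $F_N(t)$ as zero whenever it is undefined or violates this bound. It remains adapted. By Girsanov's theorem and Pinsker's inequality, the laws of $\xi+F_N$ and $\xi$ on $[0,\tau]$ are at total variation distance $O(S^{-12})$.

The truncated solution with datum $a'$ and noise $\xi+F_N$ is $\Phi^N(a',P_{\le N}F_N)$. On $\Omega_S$, it differs from $\tilde A_N$ by $O(N^{-\kappa})$, by \eqref{eq:star} and Proposition \ref{prop:local}(ii). It therefore converges on $\Omega_S$ to $\tilde A=\lim_N\tilde A_N$. Test against continuous functions from $C([0,\tau],\X)$ to $[0,1]$ and let $N\to\infty$. This shows that the law of $\tilde A$ on $\Omega_S$ is within $O(S^{-12})$ of $\PP_{a'}|_{[0,\tau]}$ in total variation.

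Let $A$ be the solution with datum $a$ and noise $\xi$. On $\Omega_S$, we have $\tilde A(\tau)=A(\tau)$ and $\sup_t\|\tilde A-A\|\le C_0\|a-a'\|\le1$. Couple $A'$ optimally to $\tilde A$ on $[0,\tau]$. Then continue $A$ and $A'$ with a common independent noise.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linger}]
\emph{Step 1: Lingering implies stagnation.} Suppose that $g$ lingers, and rescale. Then $B$ has norm at most $\eps=CK\Lambda^{\kappa-1}$. By Lemma \ref{lem:reg}(a), $g(s)$ is bounded in $\Cs^{7/4}(D_{R-3})$ for $s\ge-2$. Consequently, $A$ is bounded in $\Cs^{-\kappa}(D_{R/2})$ by a constant independent of $K$.

For $\theta\in[0,1]$ and $0\le n<L$, the difference $g(\cdot+\theta)-g$ solves an equation of the form \eqref{eq:lin} on $[n-1,n]\times D_{R-3}$. Its coefficients are bounded, and its forcing is $O(\eps)$ in $\Cs^{-\kappa}$. Lemma \ref{lem:lin}(b) gives
\[
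\sup_{s\in[n,n+1]}\|g(s)-g(n)\|_{\Cs^{7/4}(D_{R/2})}\lesssim e_n:=d_{n-1}+d_n+\eps.
\]
Since $A=B^g$, the same bound holds for $A(s)-A(n)$ in $\Cs^{-\kappa}(D_{R/2})$. Now integrate the second identity in \eqref{eq:link} over $[n,n+1]$, and freeze $A$ and $g$ at time $n$. This gives $(\dv A(n))g(n)=O(e_n)$ in $\Cs^{-1-\kappa}(D_{R/2})$. Multiplying by $g(n)^{-1}$, we obtain $\eta_n(A)\lesssim e_n$. Hence $\sum_n\eta_n(A)\lesssim\delta+L\eps$.

Choose $M$ at least as large as the bound on $A$ and the constant from Corollary \ref{cor:unstable}. Let $\delta_1$ be the constant of Proposition \ref{prop:sep} for $2M$. For small $\delta$ and large $\Lambda$, the path $A$ is then $(M,\delta_1/2)$-stagnant, and $A(0)$ has an $M$-unstable direction.

\emph{Step 2: Reduction to fixed data.} Let $\mathcal Z$ be the event that a solution, rescaled at $(0,x_0,\Lambda)$, exists on $[0,L]$ and is $(M,\delta_1/2)$-stagnant. Define $\mathcal Z'$ in the same way with $(2M,\delta_1)$. By Step 1, Lemma \ref{lem:cov}, and the strong Markov property, it suffices to prove $\PP_a(\mathcal Z)\le\Lambda^{-10}$ for deterministic $a$ such that
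\begin{itemize}
\item $\|a\|\le\Lambda^2$,
\item $a=(b')^{g'}$ with $\|b'\|\le K$ and $g'\in\Cs^{7/4}$,
\item the rescaled $a$ has an $M$-unstable direction $\phi$.
\end{itemize}

\emph{Step 3: Many perturbations.} Set $\ell=2\ell_0+16$, $C_1=12M(\ell+1)$, and $m=\lceil\Lambda^{11}\rceil$. Regard $\phi$ as a function on $\T^2$ by undoing the rescaling. For $1\le i\le m$, define
\[
u_i=\exp(i\Lambda^{-\ell}\phi),\qquad a_i=a^{u_i}.
\]
Then $\|a_i-a\|\lesssim m\Lambda^{3-\ell}$, so Lemma \ref{lem:couple} applies with $S=2\Lambda^2$. A perturbation of norm at most one changes $\sum_n\eta_n$ by $O(L\Lambda^{\kappa-1})$. Therefore
\begin{equation}\label{eq:tv}
\PP_a(\mathcal Z)\le\PP_{a_i}(\mathcal Z')+\Lambda^{-20}.
\end{equation}

We now couple the laws $\PP_{a_i}$ in a second way. Let $B'$ be one solution with datum $b'$. Let $A^{(i)}$ be the solution obtained from $B'$ and the initial gauge transformation $u_ig'$ by Lemma \ref{lem:cov}. Suppose that $T^*(B')>\Lambda^{-1}$, and that $A^{(i)}$ and $A^{(j)}$ both lie in $\mathcal Z'$ for some $i<j$. By Lemma \ref{lem:cov}, both are gauge transforms of $B'$ on $[0,L\Lambda^{-2}]$. They are thus related by a solution of \eqref{eq:u} with datum $e^{\alpha\phi}$, where $\alpha=(j-i)\Lambda^{-\ell}$. The direction $\phi$ is $2M$-unstable for the rescaled $a_i$. Proposition \ref{prop:sep} gives $\alpha\le e^{-L/(12M)}\le\Lambda^{-\ell-1}$, which is a contradiction.

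The events $\{A^{(i)}\in\mathcal Z'\}$ are therefore disjoint on $\{T^*(B')>\Lambda^{-1}\}$. By \eqref{eq:life},
\[
\sum_{i=1}^m\PP_{a_i}(\mathcal Z')\le1+m\Lambda^{-100}\le2.
\]
Averaging \eqref{eq:tv} over $i$ gives $\PP_a(\mathcal Z)\le2/m+\Lambda^{-20}\le\Lambda^{-10}$.
\end{proof}

\section{Coming down from infinity along gauge orbits}\label{sec:down}

The goal of this section is the following proposition.

\begin{proposition}\label{prop:down}
Almost surely, $T_g>\sigma$. Furthermore, for every $\eps>0$ there is $S=S(K,\eps)$, independent of $b$ and $g_0$, with the following property. With probability at least $1-\eps$, either $\sigma\le\eps$ or $\|A(t)\|\le S$ for some $t\le\eps\wedge\sigma$.
\end{proposition}

\subsection{An approximate energy identity}

Because $B$ is rough, $\partial_tg$ need not lie in $L^2$. We therefore mollify far below the scale of $g$. Let $J$ be convolution with a smooth, compactly supported probability density at length scale $h=\Lambda^{-50}$. Set
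\begin{equation}\label{eq:omega}
\omega=J\partial_tg,\qquad f=g[JB_j,g^{-1}\partial_jg].
\end{equation}

\begin{lemma}\label{lem:energy}
Let $\Lambda$ be large depending on $K$. Suppose that $\|g\|_{\Cs^{7/4}}\le\Lambda^2$ on $I=[t,t']\subset[0,\sigma]$. Then
\begin{equation}\label{eq:fbound}
|f|^2\le\Lambda^{1/10}|\nabla g|^2,\qquad\Big\|g(t')-g(t)-\int_I\omega\Big\|_{L^\infty}\le\Lambda^{-10}.
\end{equation}
If $0\le\chi\le1$ and $|\nabla\chi|\le\Lambda^2$, then
\begin{equation}\label{eq:energy}
\bigg|\Big[\int\chi^2|\nabla g|^2\Big]_t^{t'}+2\int_I\!\int\Big(\chi^2\langle\omega-f,\omega\rangle+2\chi\,\partial_j\chi\,\langle\partial_jg,\omega\rangle\Big)\bigg|\le\Lambda^{-10}.
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{eq:fbound} follow from $\|JB\|_{L^\infty}\lesssim Kh^{-\kappa}$ and $\|Jg-g\|_{C^1}\lesssim\Lambda^2h^{3/4}$. For \eqref{eq:energy}, we use the standard commutator estimate
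\[
\|J(vF)-vJF\|_{L^\infty}\lesssim h^{3/4-\beta}\|v\|_{\Cs^{3/4}}\|F\|_{\Cs^{-\beta}},\qquad0<\beta\le1/4.
\]
Let $\Pi=\partial_jg\,g^{-1}\partial_jg$. We have $\|\Pi\|_{\Cs^{3/4}}\lesssim\Lambda^6$ and $\|\partial_tg\|_{\Cs^{-1/4}}\lesssim K\Lambda^6$. In particular, $|\omega|\lesssim K\Lambda^6h^{-1/4}$. Applying $J$ to \eqref{eq:g} gives
\[
\Delta Jg=\omega+\Pi-f+O(K\Lambda^6h^{3/4-\kappa}).
\]
The matrix $g^{-1}\Pi$ is Hermitian, while $g^{-1}\partial_tg$ is skew-Hermitian. Thus $\langle\Pi,\partial_tg\rangle=0$, and the commutator estimate gives $|\langle\Pi,\omega\rangle|\lesssim K\Lambda^{12}h^{1/2}$. Insert these facts into
\[
\frac d{dt}\int\chi^2|\nabla Jg|^2=-2\int\chi^2\langle\Delta Jg,\omega\rangle-4\int\chi\,\partial_j\chi\,\langle\partial_jJg,\omega\rangle,
\]
and replace $\nabla Jg$ by $\nabla g$. The total error is $O(K^2\Lambda^{12}h^{1/2-\kappa})$, which is at most $\Lambda^{-10}$.
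\end{proof}

\subsection{A Lyapunov function}

For a small constant $c_*\in(0,1)$, fixed in the next proof, set
\[
E(t)=\int_{\T^2}|\nabla g(t)|^2,\qquad V(t)=E(t)+c_*\log\log\big(3+\|g(t)\|_{\Cs^{7/4}}\big).
\]

\begin{lemma}\label{lem:window}
Let $W$ be large depending on $K$, and let $T=W^{-1/2}$. Let $t_0>0$ be a stopping time. On the event $\{t_0<T_g\wedge\sigma,\ V(t_0)\le W\}$, one of the following holds with conditional probability at least $1-W^{-2}$:
\begin{enumerate}[label=(\Alph*)]
\item $\sigma\le t_0+T$ and $T_g>\sigma$;
\item $V(t)\le W-W^{2/3}$ for some $t\in[t_0,t_0+T]$ with $t<T_g\wedge\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: Time steps.} We construct stopping times $t_n$ and scales $\Lambda_n\ge W^{1/2}$ such that $\|\nabla g(t_n)\|_{L^\infty}\le c_1\Lambda_n$. Start with $\Lambda_0=\max(W^{1/2},C\|g(t_0)\|_{\Cs^{7/4}})$. Given $(t_n,\Lambda_n)$, let $t_n'=t_n+3\Lambda_n^{-2}$. By Lemma \ref{lem:reg}(b), $|\nabla g|\le\Lambda_n/2$ on $[t_n,t_n']$. There are two kinds of steps.
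\begin{itemize}
\item \emph{Short step.} If $\|\nabla g(t_n')\|_{L^\infty}\le c_1\Lambda_n/2$, set $t_{n+1}=t_n'$ and $\Lambda_{n+1}=\max(W^{1/2},\Lambda_n/2)$.
\item \emph{Long step.} Otherwise, let $t_{n+1}$ be the earlier of $t_n'+L\Lambda_n^{-2}$ and the first time after $t_n'$ at which $\|\nabla g\|_{L^\infty}=\Lambda_n$. Here $L=L(\Lambda_n)$. Set $\Lambda_{n+1}=\Lambda_n/c_1$.
\end{itemize}
We stop on reaching $\sigma\wedge(t_0+T)$. If this happens during some step, then $g$ exists beyond that time. The intervals $I_n=[t_n,t_{n+1}]$ satisfy
\[
3\Lambda_n^{-2}\le|I_n|\lesssim\Lambda_n^{-2}\log\Lambda_n.
\]
In particular, $\sum_n\Lambda_n^{-10}\lesssim W^{-4}$.

On $I_n$ we have $\|g\|_{\Cs^{7/4}}\lesssim\Lambda_n^{7/4}$. For $n\ge1$, this follows from Lemma \ref{lem:reg}(a), since consecutive scales are comparable. For $n=0$, it follows from Lemma \ref{lem:lin}(a). Define $\omega$ and $f$ on $I_n$ by \eqref{eq:omega} with $\Lambda=\Lambda_n$, and set
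\[
\mathsf D_n=\int_{I_n}\!\int|\omega|^2,\qquad\mathsf F_n=\int_{I_n}\!\int|f|^2.
\]
These integrals, like the Dirichlet energy, are invariant under rescaling.

In each long step, let $x_n$ be a measurably chosen maximum point of $|\nabla g(t_n')|$. By Proposition \ref{prop:linger}, the probability that $g$ lingers at some $(t_n',x_n,\Lambda_n)$ is $O(W^{-4})$. We discard this event.

\emph{Step 2: Long steps dissipate.} We claim that each completed long step satisfies
\begin{equation}\label{eq:diss}
\mathsf D_n\ge c_2/\log\Lambda_n.
\end{equation}
Rescale at $(t_n',x_n,\Lambda_n)$. Suppose first that $\|\nabla g\|_{L^\infty}$ reaches $1$. The difference $g(t_{n+1})-g(t_n')$ is then bounded in $\Cs^{7/4}$ and has gradient at least $1/2$ at some point. So its $L^2$-norm on a unit disc is $\gtrsim1$, and \eqref{eq:fbound} with Cauchy-Schwarz gives $L\mathsf D_n\gtrsim1$.

Otherwise, all conditions of Definition \ref{def:linger} except (iii) hold, so (iii) fails. By \eqref{eq:fbound},
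\[
\delta<\sum_kd_k\le((L+3)\mathsf D_n)^{1/2}+O(LR\Lambda_n^{-10}).
\]
This proves \eqref{eq:diss}.

\emph{Step 3: The energy balance.} Let $U_n=E(t_n)+c_*\log\log\Lambda_n$. Then $U_0\le W+C\log\log W$ and $V(t_n)\le U_n+1$. By \eqref{eq:energy} with $\chi=1$,
\[
E(t_{n+1})-E(t_n)\le-\mathsf D_n+\mathsf F_n+\Lambda_n^{-10}.
\]
Suppose that $U_n\le2W$. The same inequality on subintervals, together with \eqref{eq:fbound}, gives
\[
\sup_{I_n}E\le2W+1+\Lambda_n^{1/10}|I_n|\sup_{I_n}E.
\]
Hence $\sup_{I_n}E\lesssim W$ and $\mathsf F_n\lesssim W\Lambda_n^{1/10}|I_n|$.

A long step increases $\log\log\Lambda_n$ by at most $\log(1/c_1)/\log\Lambda_n$. Choose $c_*$ with $c_*\log(1/c_1)\le c_2/4$, so that \eqref{eq:diss} pays for this increase. A short step never increases $\Lambda_n$. If $\Lambda_n\ge2W^{1/2}$, it decreases $\log\log\Lambda_n$ by at least $c/\log\Lambda_n$. In both cases,
\[
U_{n+1}-U_n+\tfrac12(\mathsf D_n+\mathsf F_n)\le\Big(CW\Lambda_n^{1/10}-\frac{c\Lambda_n^2}{(\log\Lambda_n)^2}\mathbf 1_{\Lambda_n\ge2W^{1/2}}\Big)|I_n|.
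\]
The bracket is at most $CW^{1.06}$ if $\Lambda_n\le W^{3/5}$, and at most $-W^{1.19}$ otherwise. Summing, we obtain by induction that $U_n\le2W$ and
\begin{equation}\label{eq:sum}
U_n+\frac12\sum_{k<n}(\mathsf D_k+\mathsf F_k)+W^{1.19}\sum_{k<n,\ \Lambda_k>W^{3/5}}|I_k|\le W+CW^{0.56}.
\end{equation}
In particular, the scales $\Lambda_n$ are bounded. The construction thus reaches $\sigma\wedge(t_0+T)$ in finitely many steps. If $\sigma\le t_0+T$, we obtain (A).

Assume from now on that $\sigma>t_0+T$, and let $n$ be the last index with $t_n\le t_0+T$. Every step has length $O(W^{-1}\log W)$, which is much smaller than $T$. Let $t_*$ be the first $t_k\ge t_0+T/3$ with $\Lambda_k\le W^{3/5}$. Two cases are immediate.
\begin{itemize}
\item If there is no such time before $t_0+2T/3$, then the last sum in \eqref{eq:sum} is at least $T/4$. Hence $U_n\le W+CW^{0.56}-W^{0.69}/4$, and (B) holds.
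\item If $t_*\le t_0+2T/3$ and $E(t_*)<W/2$, then (B) holds at $t_*$.
\end{itemize}
It remains to treat the case $t_*\le t_0+2T/3$ and $E(t_*)\ge W/2$.

\emph{Step 4: Many points of concentration.} Let $\lambda(x)=|\nabla g(t_*,x)|/c_1$, so that $\lambda\le W^{3/5}$. Since $E(t_*)\ge W/2$ and $c_1\le1/20$, the set $\{\lambda\ge W^{1/2}\}$ has measure at least $W^{-1/5}$. Let $\bar R=(\log W)^3$. Choose a maximal $8\bar RW^{-1/2}$-separated subset of this set. Its cardinality $m$ satisfies
\[
W^{4/5}(\log W)^{-6}\lesssim m\lesssim W.
\]
From each of its points $x$, move to a point $x'$ with $|x'-x|\le\bar R/\lambda(x)$ and $\lambda(x')>2\lambda(x)$. Repeat this for as long as possible. The total distance traveled is at most $2\bar RW^{-1/2}$.

We end with points $z_i$ and scales $\lambda_i=\lambda(z_i)\in[W^{1/2},W^{3/5}]$. The discs $z_i+D_{\bar R/\lambda_i}$ are disjoint, and $|\nabla g(t_*)|\le2c_1\lambda_i$ on the $i$-th disc. All choices can be made $\mathcal F_{t_*}$-measurably. By Proposition \ref{prop:linger}, outside an event of probability $O(W^{-4})$, the map $g$ lingers at none of the $(t_*,z_i,\lambda_i)$.

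\emph{Step 5: Each point dissipates.} Rescale at $(t_*,z_i,\lambda_i)$, and note that $R+2\le\bar R$. We claim that
\begin{equation}\label{eq:each}
\Theta_i:=\int_{-4}^L\int_{D_{\bar R}}\big(|\omega|^2+|f|^2\big)\ge c_3/L
\end{equation}
for a small constant $c_3>0$. Suppose not. For $y\in D_R$, let $\chi$ be a cutoff which equals one on $y+D_1$ and is supported in $y+D_2$. Let $e(s)=\int\chi^2|\nabla g(s)|^2$, so that $e(0)\le16\pi c_1^2$. In the original variables, $|\nabla\chi|\lesssim W^{3/5}$, so \eqref{eq:energy} applies in every step. Summing it forwards and backwards from $t_*$, we obtain
\[
\sup_{[-4,L]}e\le e(0)+C\Theta_i+C\Big(L\Theta_i\sup_{[-4,L]}e\Big)^{1/2}+CW^{-4}.
\]
Thus $\sup e\le2e(0)+Cc_3+CW^{-4}\le\eps_0$. Lemma \ref{lem:reg}(c) now gives $|\nabla g|\le4$ on $[-3,L]\times D_R$. Moreover, $|\nabla g(0,0)|=c_1$, and \eqref{eq:fbound} gives
\[
\sum_kd_k\lesssim(L\Theta_i)^{1/2}+LRW^{-4}.
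\]
The right-hand side is below $\delta$ for small $c_3$. Finally, $\|\nabla g(t_*)\|_{L^\infty}\le\lambda_i^{3/2}$ in the original variables. So $g$ lingers at $(t_*,z_i,\lambda_i)$, which was excluded. This proves \eqref{eq:each}.

The cylinders in \eqref{eq:each} are disjoint and lie in $[t_0,t_n]\times\T^2$. Therefore
\[
\sum_{k<n}(\mathsf D_k+\mathsf F_k)\gtrsim W^{4/5}(\log W)^{-7}.
\]
Together with \eqref{eq:sum}, this yields (B) at time $t_n$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:down}}

Let $W_k=(k/3)^3$, so that $W_k-W_k^{2/3}\le W_{k-1}$. Fix a large $k_0$. Start at any positive stopping time before $T_g\wedge\sigma$, and apply Lemma \ref{lem:window} successively at the levels $W_k,W_{k-1},\dots,W_{k_0+1}$. Here $k$ is determined by the starting value of $V$. Whatever this value is, the probability of a failure and the time used are at most
\[
\sum_{k>k_0}W_k^{-2}\lesssim k_0^{-5}\qquad\text{and}\qquad\sum_{k>k_0}W_k^{-1/2}\lesssim k_0^{-1/2}.
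\]
If there is no failure, then within this time either $g$ survives past $\sigma$, or $V$ reaches a value at most $W_{k_0}$.

Fix $t'>0$, and let $s_j$ be the first time after $t'$ at which $V\ge j$. On the event $\{t'<T_g\le\sigma\}$, the local theory for \eqref{eq:g} gives $V(t)\to\infty$ as $t\uparrow T_g$. Hence $s_j\uparrow T_g$, and the procedure started at $s_j$ fails for all large $j$. By Fatou's lemma, this event has probability $O(k_0^{-5})$. Letting $k_0\to\infty$ and $t'\to0$ shows that $T_g>\sigma$ almost surely.

For the second claim, start the procedure at time $\eps/2$, with $k_0$ large depending on $K$ and $\eps$. A bound on $V(t)$ at a time $t\le\sigma$ bounds $A(t)=B(t)^{g(t)}$. \qed

\section{Proofs of the main results}\label{sec:proofs}

We need one more consequence of the local theory.

\begin{lemma}[Irreducibility]\label{lem:irr}
For all $a\in\X$, $t>0$, and nonempty open $O\subset\X$, we have $\PP_a(T^*>t,\ A(t)\in O)>0$.
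\end{lemma}

\begin{proof}
Let $O$ be the ball of radius $\eps$ around $a_1$, and let $\|a\|\le S$. The forcing $F=\tau^{-1}H_t(a_1-a)$ lies in $L^2([0,\tau]\times\T^2)$. By \eqref{eq:star}, $\|P_{\le N}F\|_*$ is bounded uniformly in $N$ and $\tau$. Proposition \ref{prop:local}(iii) gives
\[
\Phi^N_\tau(a,P_{\le N}F)=H_\tau\big(a+P_{\le N}(a_1-a)\big)+Z_N(\tau)-H_\tau Z_N(0)+\mathcal R(\tau).
\]
If $\tau\le\tau(S,a_1,\eps)$, then with positive probability these solutions are uniformly bounded on $[0,\tau]$ and end within $\eps/2$ of $a_1$ for all large $N$. They are the truncated solutions for the noise $\xi+F$. By the Cameron-Martin theorem, the lemma holds for all such $\tau$ and all $\|a\|\le S$. For general $t$, take $S$ so large that its ball contains $a$ and $O$. Then use the Markov property with $\tau=t/n$ and $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gwp}]
Proposition \ref{prop:down} holds for every $K>\|b\|$, so $T_g\ge T^*(B)\wedge\frac12$ almost surely. By Lemma \ref{lem:cov} and \eqref{eq:life},
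\[
\PP_a(T^*\le t)\le t^{100}\qquad\text{if }\orb a<K\text{ and }t\le t(K)\wedge\tfrac14.
\]
Consider the solution from Proposition \ref{prop:orbit}. The Markov property at the multiples of $t$ gives
\[
\PP\Big(T^*\le T,\ \orb{A(s)}<K\text{ for all }s<T^*\Big)\le(T/t+1)\,t^{100}.
\]
Let $t\to0$ and then $K\to\infty$. By Proposition \ref{prop:orbit}, this solution is almost surely global.

Hence the function $\pi(a)=\PP_a(T^*<\infty)$ vanishes at some point. By the Markov property and Lemma \ref{lem:irr}, it vanishes on a dense set. It is continuous by Lemma \ref{lem:couple}, so it vanishes everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cov}]
By Theorem \ref{thm:gwp}, both solutions in Lemma \ref{lem:cov} are global. Thus $T_g\ge1$ and $A=B^g$ on $[0,1)$. Now iterate, restarting at the multiples of $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
We first show that $\{\mathsf P_1(a,\cdot):\orb a<K\}$ is tight for every $K$. Fix $\eps>0$, and write $a=b^{g_0}$ with $\|b\|<K$. By Proposition \ref{prop:local}, there are $K'>K$ and $\eps'\le\eps$ such that the time $\sigma$ associated with $K'$ exceeds $\eps'$ with probability at least $1-\eps$. By Proposition \ref{prop:down}, with probability at least $1-2\eps$, the solution enters a fixed ball of $\X$ by time $1/2$.

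A short fixed time later, it lies in a fixed compact set with conditional probability at least $1-\eps$. This follows from Proposition \ref{prop:local}(iii) and the compact embedding $\Cs^{1-2\kappa}\subset\X$. Finally, Theorem \ref{thm:gwp} and continuous dependence show that $(t,a)\mapsto\mathsf P_t(a,\cdot)$ is weakly continuous. So these laws are tight when $t\le1$ and $a$ ranges over a compact set. The strong Markov property gives the claimed tightness.

For the solution from Proposition \ref{prop:orbit}, it follows that the laws of $A(t)$, $t\ge1$, are tight. The Krylov-Bogoliubov theorem provides an invariant probability measure $\nu$. For each $t>0$, the operator $\mathsf P_t$ is strong Feller by Lemma \ref{lem:couple} and irreducible by Lemma \ref{lem:irr}. By the Doob-Khasminskii theorem \cite{DPZ,Sei}, an invariant probability measure of such a semigroup is unique and attracts all transition probabilities in total variation. In particular, the law of $A(t)$ converges to $\nu$ in total variation. Its image on orbits is the Yang-Mills measure at all times, so the same holds for $\nu$.
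\end{proof}

\appendix

\section{Identification of the two solution theories}\label{app}

We recall the setting of \cite{CCHS}. The size of the torus is immaterial, since it can be absorbed into the inner product on $\g$. There is a separable Banach space $\Omega^1=\Omega^1_{1-\kappa}$ with $\Cs^{1-2\kappa}\subset\Omega^1\subset\X$. The group $\mathcal G$ acts on it, and the linear stochastic object is continuous in it.

Fix a non-anticipative space-time mollifier, and a linear map $\mathsf m$ on $\g$ commuting with $\Ad$. The solutions of \eqref{SYM} with mollified noise and the extra term $\mathsf mA$ converge in probability, up to blow-up in $\Omega^1$. We call the limit the \emph{solution with mass $\mathsf m$}.

A \emph{generative process} with mass $\mathsf m$ follows this solution, but may jump within its orbit at a sequence of stopping times. It dies only when the infimum of the $\Omega^1$-norm over its orbit diverges. Such a process exists for every datum, by restarting from nearly minimal representatives. We use three results.
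\begin{enumerate}[label=(R\arabic*)]
\item There is a mass $\bar{\mathsf m}$ for which the orbit of every generative process is a continuous Markov process $X$, whose law depends only on the initial orbit \cite[Theorems 2.9 and 2.13]{CCHS}.
\item If $\mathsf m\ne\bar{\mathsf m}$, there is a smooth $\tilde g$ such that generative processes with mass $\mathsf m$ and data $0$ and $0^{\tilde g}$ never have orbit processes of the same law \cite[Corollary 8.3]{CS}.
\item The Yang-Mills measure of the trivial bundle is an invariant probability measure for $X$. This is the main theorem of \cite{CS}. In particular, the stationary process never dies.
\end{enumerate}

\begin{proposition}\label{prop:ident}
For data in $\Omega^1$, the solution of \cite{BC} is the solution with mass $\bar{\mathsf m}$.
\end{proposition}

\begin{proof}
\emph{Step 1: It is the solution with some mass.} Let $\varrho$ be a smooth space-time kernel with the symmetries of the square. Let $\mathsf K$ be the truncated heat kernel, and set $k=\mathsf K*\varrho$. The computation in \cite[Section 6.2]{CCHS} uses only these symmetries of the mollifier. It shows that the BPHZ-renormalized equation for the noise $\varrho*\xi$ has the counterterm $c(\varrho)\operatorname{ad}_{\mathrm{Cas}}A$, where $\mathrm{Cas}$ is the quadratic Casimir and
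\[
c(\varrho)=2\int\nabla k\cdot\nabla(\mathsf K*k)-\int k^2.
\]
Write $(\partial_t-\Delta)\mathsf K=\delta_0+\mathsf Q$, with $\mathsf Q$ smooth and compactly supported. Integration by parts gives
\[
c(\varrho)=\int k\,(\mathsf Q*k)+\int(\mathsf K*k)(\varrho+\mathsf Q*\varrho).
\]
In two dimensions, $\mathsf K*\mathsf K$ is bounded. Hence $|c(\varrho)|\lesssim\|\varrho\|_{L^1}^2$.

Let $\varrho_N$ be the kernel of $P_{\le N}$ times a time mollifier. We choose the latter so narrow that the solutions driven by $\varrho_N*\xi$, without counterterm, still converge in probability to the solution of \cite{BC}. The kernels $\varrho_N$ are bounded in $L^1$. So $c(\varrho_N)$ converges along a subsequence, and the noises $\varrho_N*\xi$ satisfy a uniform spectral gap inequality and converge to $\xi$.

For such sequences of noises, the BPHZ models converge to a limit that does not depend on the sequence \cite{HS}; see also \cite{CH}. The stochastic convolutions converge in $C_t\X$ as well. By continuity of the solution map in \cite{CCHS}, the solution of \cite{BC} is the solution with some mass $\mathsf m$. The lifetimes in $\Omega^1$ and $\X$ agree, because for positive times the solution differs from the linear object by a $\Cs^{1-2\kappa}$-valued process, by Proposition \ref{prop:local}(iii).

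\emph{Step 2: The mass is $\bar{\mathsf m}$.} Let $\tilde g$ be smooth, and let $B$ be a generative process with mass $\mathsf m$ and datum $0$. Solve \eqref{eq:g} with $g_0=\tilde g$, up to a stopping time $\varsigma<1$ before $T_g$ and before the first jump of $B$. Consider the process that equals $B^g$ before $\varsigma$ and $B$ from then on. By Lemma \ref{lem:cov}, it is generative with mass $\mathsf m$ and datum $0^{\tilde g}$. It has the same orbit process as $B$. By (R2), $\mathsf m=\bar{\mathsf m}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:orbit}]
Take for $A_0$ a measurable representative in $\Omega^1$ of an orbit distributed according to the Yang-Mills measure. Stop the solution when its $\Omega^1$-norm first exceeds $j$, and continue it as a generative process. By Proposition \ref{prop:ident}, (R1), and (R3), the resulting orbit process is the stationary process $X$.

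Since $X$ is continuous and does not die, the infimum of the $\Omega^1$-norm over $X(t)$ is almost surely bounded on $[t_1,t_1+T]$. The law of its supremum over this interval depends on neither $t_1$ nor $j$. Up to a constant, this infimum dominates $\orb{\cdot}$. Letting $j\to\infty$ proves both claims.
\end{proof}

\end{document}
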